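# Highly connected graphs with no large induced star are Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $10^9r$-connected $K_{1,r+1}$-free graph is Hamilton-connected. The linear dependence on $r$ is best possible. Whether any connectivity forces a Hamilton cycle in these graphs is a problem going back to Jackson and Wormald (1990), and it was open even for $K_{1,4}$-free graphs. The theorem also proves the conjecture of Gu, Lai and Song that sufficiently highly connected line graphs of hypergraphs of bounded rank are Hamiltonian.

## 1. Introduction

All graphs are finite, and simple unless called multigraphs. A graph is *$K_{1,r+1}$-free* if no vertex has $r+1$ pairwise nonadjacent neighbours. The case $r=2$ gives the claw-free graphs. The line graph of a hypergraph of rank at most $r$ is $K_{1,r+1}$-free.

**Problem A.** Given $r\ge 3$, is there an $f(r)$ such that every $f(r)$-connected $K_{1,r+1}$-free graph is Hamiltonian?

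This goes back to Jackson and Wormald [7], who asked whether connectivity $r+1$ suffices. Gu, Lai and Song [5] conjectured the following special case.

**Conjecture B.** For every $r\ge2$ there is a $\phi(r)$ such that every $\phi(r)$-connected line graph of a hypergraph of rank $r$ is Hamiltonian.

### Previous results

- Kaiser and Vrána [10] proved that 5-connected claw-free graphs of minimum degree at least 6 are Hamilton-connected.
- Ryjáček, Vrána and Wang [16] proved that 6-connected $K_{1,4}$-free graphs are Hamiltonian if they also have no induced $K_{1,4}+e$.
- Kaiser and Vrána [11] proved Conjecture B for $r=3$, with $\phi(3)=52$. They also record that Problem A is open. See [15] for a recent account of the rank 3 case.

To my knowledge, Problem A was open for every $r\ge3$, and Conjecture B for every $r\ge4$.

### New results

**Theorem 1.** For every $r\ge2$, every $10^9r$-connected $K_{1,r+1}$-free graph is Hamilton-connected.

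This solves Problem A and proves Conjecture B. It is a local version of the Chvátal–Erdős theorem [3]: up to a constant factor, the connectivity need only exceed the independence numbers of the neighbourhoods.

The order of magnitude is optimal for both problems. Indeed, $K_{r-1,r}$ is $(r-1)$-connected and non-Hamiltonian, and it is the line graph of its dual hypergraph, which has rank $r$.

A graph $G$ is *$t$-tough* if $G-X$ has at most $\max\{1,|X|/t\}$ components for every $X\subseteq V(G)$. We prove the following stronger statement, which is a case of Chvátal's toughness conjecture [2].

**Theorem 2.** For every $r\ge 2$, every $10^8$-tough $K_{1,r+1}$-free graph of minimum degree at least $10^9r$ is Hamilton-connected.

To deduce Theorem 1, let $G$ be $\kappa$-connected and $K_{1,r+1}$-free, and suppose $G-X$ has $p\ge2$ components. Each component has at least $\kappa$ neighbours in $X$, and each vertex of $X$ has neighbours in at most $r$ components. Hence $p\kappa\le r|X|$, and $G$ is $(\kappa/r)$-tough.

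For line graphs, a short argument gives a bound that is better for moderate $r$.

**Theorem 3.** For $r\ge2$, every $8r^2$-connected line graph of a hypergraph of rank at most $r$ is Hamiltonian.

The constants are not optimised, and those of [10, 11, 16] are smaller in the cases they cover. We do not decide whether the specific values $f(r)=r+1$ and $\phi(r)=2r$ proposed in [7] and [5] suffice.

### Method

We use the root-graph viewpoint found in Kashima's paper [12] on 2-factors of claw-free graphs. Kashima works with closed trails in a root graph whose vertices stand for cliques, and applies Hall's theorem to the pieces of an extremal system. Either the pieces have disjoint representatives and can be merged, or the obstruction gives a better system or an independent set too large for its degrees.

The root graph in [12] comes from Ryjáček's closure, which is not available for $r\ge3$. We build one whose vertices are squares of paths, and we use a version of Hall's theorem for spanning trees (Lemma 4). In the main step (Proposition 10), an obstruction again gives an independent set with too few neighbours.

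Lemma 4 is a special case of results of Aharoni and Berger [1]. We prove it by the alternating argument of Haxell [6]. Hall-type theorems were applied to toughness by Kabela and Kaiser [9], and $T$-connectors were applied to Conjecture B in [11]. The rounding in Section 3 adapts the iterative relaxation method of [8, 13, 14]. Apart from textbook facts, the only results used without proof are Theorem 5 and Lemma 6.

An edge or path *crosses* a partition if its ends lie in different classes. We use the following standard fact.

**(P)** If $O$ is a set of an even number of vertices of a tree, then some set of edges of the tree has odd degree exactly at the vertices of $O$.

## 2. Selecting compatible spanning trees

**Lemma 4.** Let $\Gamma_1,\dots,\Gamma_n$ be disjoint multigraphs, with a reflexive and symmetric relation, called *conflict*, on the set of all their edges. Assume the following.

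> Whenever $\mathcal P_i$ is a partition of $V(\Gamma_i)$ for each $i$, with $q=\sum_i(|\mathcal P_i|-1)\ge1$, and $Y$ is a set of at most $2q$ edges, some $\Gamma_i$ has an edge that crosses $\mathcal P_i$ and conflicts with no member of $Y$.

Then one can choose a spanning tree of each $\Gamma_i$ so that no two distinct chosen edges conflict.

*Proof.* Call a spanning forest of $\bigcup_i\Gamma_i$ *clean* if no two distinct edges of it conflict. Suppose that every clean forest has more than $n$ components.

Consider tuples $(F;e_1,\dots,e_j)$, with $j\ge0$, where $F$ is a clean forest with the maximum number of edges. Let $B_i$ be the set of edges of $F$ that conflict with $e_i$, and put $B_{<i}=\bigcup_{l<i}B_l$. We require, for each $i$, that

(a) $e_i$ joins different components of $F-B_{<i}$;

(b) $e_i$ conflicts with no member of $\{e_1,\dots,e_{i-1}\}\cup B_{<i}$.

The $e_i$ are then distinct and outside $F$, and the $B_i$ are disjoint. Among the finitely many such tuples, choose one for which $(|B_1|,\dots,|B_j|,\infty)$ is lexicographically least.

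Suppose that all the $B_i$ are nonempty, and let $B$ be their union. The components of $F-B$ give partitions with $q>|B|$. The set $Y=B\cup\{e_1,\dots,e_j\}$ has at most $2|B|$ members. The hypothesis supplies an edge $e_{j+1}$ that extends the tuple, contradicting minimality.

So $B_h=\emptyset$ for some $h$. By the maximality of $F$, the graph $F+e_h$ contains a cycle $C$. By (a), $C$ meets $B_{<h}$. Take the least $i$ such that $C$ contains an edge $f\in B_i$. Then $F'=F+e_h-f$ is a maximum clean forest.

For $l\le i$, the cycle $C$ avoids $B_{<l}$, so $F'-B_{<l}$ and $F-B_{<l}$ have the same components. Also, $e_h$ conflicts with none of $e_1,\dots,e_i$. Thus $(F';e_1,\dots,e_i)$ is a valid tuple, with conflict sets $B_1,\dots,B_{i-1},B_i\setminus\{f\}$. This contradicts minimality. ∎

If $\Gamma_i$ has two vertices, a spanning tree is a single edge. So the lemma can choose representatives and trees at the same time.

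The next proof shows our method in its simplest form. It is not needed for Theorem 2.

*Proof of Theorem 3.* Let $G$ be the line graph. For a point $z$ of the hypergraph, let $K_z$ be the clique of hyperedges containing $z$. Put $T=\{z:|K_z|>8r\}$. Since $G$ has minimum degree at least $8r^2$, the cliques $K_z$ with $z\in T$ cover $V(G)$. We may assume $|T|\ge2$, since otherwise $G$ is complete.

Define a multigraph on $T$ with one edge $zz'$ for each path of $G$ that has one or two vertices, starts in $K_z$ and ends in $K_{z'}$, where $z\ne z'$. Two edges conflict if their paths meet. We check the hypothesis of Lemma 4 for two copies of this multigraph.

If it fails, take the partition with more classes, say $p\ge2$. Then $q\le 2(p-1)$, so some $X\subseteq V(G)$ with $|X|\le8(p-1)$ meets the paths of all crossing edges. Label each $v\notin X$ by the class of any $z\in T$ with $v\in K_z$. This label is well defined, and it is constant on each component of $G-X$.

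Say that $x\in X$ *touches* a class $C$ if $x\in K_z$ for some point $z$ such that $z\in C$ or $K_z$ has a vertex labelled $C$. Each point accounts for at most one class, so $x$ touches at most $r$ classes.

A class that is not used as a label is touched by more than $8r$ vertices, because its cliques lie in $X$. If at least two labels are used, then the vertices touching any one of them separate $G$, so they also number more than $8r$. Hence $r|X|>8r(p-1)$, a contradiction.

We obtain two spanning trees whose paths are all disjoint. By (P), the first tree together with part of the second has an Euler tour. Concatenate the corresponding paths along this tour. Insert each unused vertex of $G$ at a visit to some $z\in T$ whose clique contains it. The result is a Hamilton cycle. ∎

## 3. Disjoint connecting paths from toughness

Let $T\subseteq V(G)$. A *$T$-path* has two distinct ends in $T$ and no other vertex in $T$. A *$T$-connector* is a union of edge-disjoint $T$-paths such that replacing each path by an edge between its ends gives a connected multigraph on $T$.

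Write $\partial A$ for the set of edges with exactly one end in $A$. A set $A$ *separates* $T$ if both $T\cap A$ and $T\setminus A$ are nonempty. For a vector $x$ and a set $B$ of its coordinates, $x(B)$ is the sum of those coordinates.

**Theorem 5** (DeVos, McDonald and Pivotto [4]). If $|\partial A|\ge6k+6$ for every $A$ separating $T$, then $G$ contains $k$ edge-disjoint $T$-connectors.

We also use the standard uncrossing lemma, in the following special case.

**Lemma 6** (Jain [8]). Let $E_0,E_1$ be disjoint edge sets on a vertex set $V\supseteq T$, and let $\lambda$ be a positive integer. For $A\subseteq V$ put
$$g(A)=\lambda\cdot\mathbf 1[A\text{ separates }T]-|E_0\cap\partial A|.$$
Let $x\in(0,1)^{E_1}$ satisfy $x(E_1\cap\partial A)\ge g(A)$ for all $A$, and call $A$ *tight* if equality holds. Then there is a laminar family $\mathcal L$ of tight sets such that the incidence vectors of the sets $E_1\cap\partial A$, for $A\in\mathcal L$, form a basis of the span of the corresponding vectors of all tight sets.

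**Proposition 7.** Let $T$ be an independent set in $G$ with $|T|\ge2$, and let $k\ge1$. Suppose that, for every $X\subseteq V(G)\setminus T$, at most
$$1+\frac{|X|}{96(k+1)}$$
components of $G-X$ meet $T$. Then there is a family of internally vertex-disjoint $T$-paths such that every partition $\mathcal P$ of $T$ is crossed by at least $k(|\mathcal P|-1)$ of them.

*Proof.* Taking $X=\emptyset$ shows that $T$ lies in one component, so we may assume $G$ is connected. Put $V=V(G)$, $\lambda=6k+6$ and $\tau=16\lambda=96(k+1)$.

**Step 1: a fractional solution.** We find $x\in\mathbb R_{\ge0}^{E(G)}$ with
$$x(\partial A)\ge\lambda\ \text{ for all } A\text{ separating }T,\qquad x(\partial v)\le\tfrac14\ \text{ for all }v\notin T.\tag{1}$$

Call a vector *connecting* if it is the sum of the incidence vectors of $|T|-1$ paths whose union is connected and contains $T$. We claim that for every probability vector $y$ on $V\setminus T$ there is a connecting vector $z$ with
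$$\sum_{v\notin T}y_v\,z(\partial v)\le4/\tau.\tag{2}$$
Given this, the minimax theorem yields a convex combination $\bar z$ of connecting vectors with $\bar z(\partial v)\le4/\tau$ for all $v\notin T$. Then $x=\lambda\bar z$ satisfies (1).

To prove the claim, put $y=0$ on $T$ and give each edge $uv$ length $y_u+y_v$. The left side of (2) is the total length of the paths forming $z$. Choose shortest paths that realise a minimum spanning tree on $T$ for the resulting distances. By Kruskal's algorithm, their total length is
$$\int_0^\infty(p(\theta)-1)\,d\theta,$$
where $p(\theta)$ is the number of components of the graph on $T$ that joins pairs at distance at most $\theta$.

Let $h(v)$ be the distance from $v$ to $T$. For $\rho>0$ put
$$X_\rho=\{v\notin T:|h(v)-\rho|\le y_v\}.$$
Call $v$ *low* if $h(v)+y_v<\rho$. All vertices of $T$ are low. Suppose $u$ is low and $v\notin X_\rho$ is adjacent to $u$. Then $h(v)-y_v\le h(u)+y_u<\rho$, so $v$ is low too. Moreover, a vertex of $T$ nearest to $u$ and one nearest to $v$ are at distance less than $2\rho$.

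It follows that $p(2\rho)$ is at most the number of components of $G-X_\rho$ that meet $T$. Hence $p(2\rho)-1\le|X_\rho|/\tau$, and the total length is at most
$$\frac2\tau\int_0^\infty|X_\rho|\,d\rho\le\frac2\tau\sum_v2y_v=\frac4\tau.$$
This proves (2).

**Step 2: rounding.** We find a spanning subgraph in which every cut separating $T$ has at least $\lambda$ edges and every vertex outside $T$ has degree at most 3.

For a spanning subgraph $G'$ and a set $Z\subseteq V\setminus T$, let $E_1$ be the set of edges of $G'$ that meet $Z$, and let $E_0=E(G')\setminus E_1$. With $g$ as in Lemma 6, let $\Pi$ be the polytope of all $x\in\mathbb R_{\ge0}^{E_1}$ such that
$$x(E_1\cap\partial A)\ge g(A)\quad(A\subseteq V),\qquad x(E_1\cap\partial v)\le\tfrac14\quad(v\in Z).$$
Call $(G',Z)$ *feasible* if $\Pi\ne\emptyset$ and all vertices outside $T\cup Z$ have degree at most 3 in $G'$. By Step 1, $(G,V\setminus T)$ is feasible. Choose a feasible pair minimising $|E(G')|+|Z|$. If $Z=\emptyset$, then $G'$ is the required subgraph. Suppose $Z\ne\emptyset$.

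Every $v\in Z$ has degree at least 4 in $G'$. Otherwise we could remove it from $Z$, since an edge $e$ that moves to $E_0$ then contributes $1\ge x_e$ to its cuts. Also, every $x\in\Pi$ satisfies $0<x_e\le1/4$ for all $e\in E_1$, since an edge with $x_e=0$ could be deleted.

Let $x$ be an extreme point of $\Pi$, and take $\mathcal L$ from Lemma 6. The tight constraints have rank $|E_1|$, so $|E_1|\le|\mathcal L|+|Z|$. For the rest of this step, degrees and cuts refer to $E_1$. Put $\sigma(v)=\deg(v)-2$ for $v\in Z$, and $\sigma(v)=\deg(v)$ otherwise. Then
$$\sigma(V)=2|E_1|-2|Z|\le2|\mathcal L|.\tag{3}$$
We have $\sigma\ge2$ on $Z$, so $\mathcal L\ne\emptyset$. We also have $x(\partial v)\le\sigma(v)/4$ for every vertex $v$.

View $\mathcal L$ as a forest under inclusion.

- If $A$ has no child, then $x(\partial A)$ is a positive integer, so $\sigma(A)\ge4$.
- If $A$ has exactly one child $A'$, then $\partial A\ne\partial A'$, while $x(\partial A)-x(\partial A')$ is an integer. So $\partial(A\setminus A')=\partial A\,\triangle\,\partial A'$ has at least two edges. Hence $\sigma(A\setminus A')\ge2$, whether or not $A\setminus A'$ meets $Z$.

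Let $\ell_0$ and $\ell_1$ count the members of these two kinds. The vertex sets whose $\sigma$-values we have bounded are disjoint, and fewer than $\ell_0$ members have two or more children. Therefore $\sigma(V)\ge4\ell_0+2\ell_1>2|\mathcal L|$, contradicting (3).

**Step 3: the paths.** Apply Theorem 5 to the subgraph from Step 2. Vertices outside $T$ have degree at most 3 there, so edge-disjoint $T$-paths are internally vertex-disjoint. Each of the $k$ connectors supplies at least $|\mathcal P|-1$ paths that cross $\mathcal P$. ∎

## 4. Strips

A *strip* of order $L$ is a copy, not necessarily induced, of the square of a path. It has distinct vertices $p_1,\dots,p_L$ and the edges $p_ip_j$ with $1\le|i-j|\le2$.

**Lemma 8.** A $K_{1,r+1}$-free graph $G$ of minimum degree at least $(3L+1)r$ contains a strip of order $L$.

*Proof.* By Turán's theorem, the neighbourhood of a vertex of degree $n$ spans at least $n(n/r-1)/2\ge3Ln/2$ edges. So $G$ has at least $L|E(G)|$ triangles.

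Repeatedly delete an edge that lies in fewer than $L$ remaining triangles. This destroys fewer than $L|E(G)|$ triangles in total, so some edges survive. Each surviving edge lies in at least $L$ surviving triangles. We can now build a strip greedily in the surviving graph. ∎

Given a family of disjoint strips, two of their vertices are *close* if they are equal or are consecutive in one strip. A set is *spread* if no two distinct members are close. The next lemma lets strips play the role of cliques.

**Lemma 9.** Let $A$ be a nonempty spread set of vertices of a strip $Q$, and let $\mu$ be a perfect matching on $A$ consisting of new edges. Then the multigraph $Q+\mu$ has a Hamilton cycle that contains $\mu$.

*Proof.* Identify $p_i$ with $i$. Split $Q$ into consecutive intervals $Q_1,\dots,Q_m$, each containing exactly two vertices of $A$.

Consider one interval $[a,b]$, with vertices $u<v$ of $A$. We have $u+2\le v$. Start at $u$, descend in steps of two, cross the edge $\{a,a+1\}$, and ascend in steps of two to $u+1$. Continue in steps of one to $v-1$. Then ascend in steps of two, cross $\{b-1,b\}$, and descend in steps of two to $v$. Some of these runs may be empty. This is a Hamilton $u$–$v$ path of the interval. It contains the two distinct edges $\{a,a+1\}$ and $\{b-1,b\}$.

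These paths and $\mu$ form a 2-factor. For $i=1,\dots,m-1$ in turn, let $b$ be the last vertex of $Q_i$. If $Q_i$ and $Q_{i+1}$ lie on different cycles, replace the edges $\{b-1,b\}$ and $\{b+1,b+2\}$ by $\{b-1,b+1\}$ and $\{b,b+2\}$. This merges the two cycles. At the end only one cycle remains. ∎

## 5. A criterion for a Hamilton cycle

Let $\mathcal Q$ be a family of disjoint strips with total vertex set $W$. An *ear* is a path whose ends lie in different strips and whose interior avoids $W$. It may be a single edge. We identify each class of a partition of $\mathcal Q$ with the union of its strips. A family of ears is *$k$-connecting* if every partition $\mathcal P$ of $\mathcal Q$ is crossed by at least $k(|\mathcal P|-1)$ of them.

For $A\subseteq W$, let $\overline A$ be the set of vertices close to a member of $A$. Thus $|\overline A|\le3|A|$.

**Proposition 10.** Let $H$ be a loopless multigraph. Let $\mathcal Q$ be a family of at least two disjoint strips in $H$, with total vertex set $W$, and put $S=V(H)\setminus W$. Suppose that

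1. every independent set $I\subseteq S$ has at least $800|I|$ neighbours in $W$;
2. $\mathcal E$ is an 800-connecting family of vertex-disjoint ears whose ends form a spread set;
3. $M$ is a matching in $H[S]$ with no vertex on an ear of $\mathcal E$.

Then $H$ has a Hamilton cycle that contains $M$.

*Proof.* In this proof, "ear" means a member of $\mathcal E$. We first cover $S$ by paths. We then use Lemma 4 to choose three things at once: edges attaching these paths to strips, a tree of ears connecting the strips, and a tree of modifications for correcting parities.

**Step 1: covering $S$.** Let $S_1$ be the set of interior vertices of ears, and let $S_2=S\setminus S_1$. A *linear forest* is a disjoint union of paths, possibly trivial. Take an edge-maximal spanning linear forest $F_1$ of $H[S_1]$ that contains the interior path of every ear. Take an edge-maximal spanning linear forest $F_2$ of $H[S_2]$ that contains $M$.

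Give each $v\in S_i$ exactly $2-\deg_{F_i}(v)$ *slots*. Each path of $F_i$ has two slots. By maximality, ends of different paths of the same $F_i$ are nonadjacent. Hence:

$$\text{the vertices carrying any $a$ slots include an independent set of size at least $a/4$.}\tag{4}$$

Call an edge of $F_1$ a *join* if it lies on no ear. A join connects two different ears. Call an ear edge between $S_1$ and $W$ an *end edge*. At each $v\in S_1$, the number of end edges equals the number of joins plus the number of slots. Fix a bijection at each such vertex. This assigns one end edge to each slot in $S_1$, and two end edges to each join.

For an ear $E$, let $R(E)\subseteq W$ consist of the two ends of $E$, together with the $W$-ends of the end edges assigned to joins that meet $E$. Every member of $R(E)$ is an end of some ear, and

$$|R(E)|\le4,\qquad\text{each vertex of $W$ lies in at most two of the sets $R(E)$.}\tag{5}$$

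**Step 2: the objects to be selected.** Suppose an ear edge with end $z$ is deleted. To *redirect* $z$ means the following. If $z\in S$, we add an edge from $z$ to some $w\in W$, and call $w$ a *new port*. If $z\in W$, we add nothing, and call $z$ an *old port*.

A *switch* is an operation of one of two types.

- *Type 1.* Delete an edge $xy$ of an ear, and redirect both $x$ and $y$.
- *Type 2.* Delete edges $xy$ and $x'y'$ of two different ears, where $y,y'\in S$ are adjacent. Add $yy'$, and redirect $x$ and $x'$.

In both cases we require that the two ports lie in different strips. We also require that no new port lies in $\overline{R(E)}$ for an ear $E$ involved in the switch.

We now define disjoint multigraphs, in which each edge *uses* certain vertices of $W$.

- For each slot, at a vertex $v$, take a two-vertex multigraph with one edge for each neighbour $w\in W$ of $v$. This edge uses $w$.
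- On a copy of $\mathcal Q$, let $\Gamma_{\rm ear}$ have one edge for each ear $E$, joining the strips that contain its ends. This edge uses $R(E)$.
- On another copy of $\mathcal Q$, let $\Gamma_{\rm sw}$ have one edge for each switch, joining the strips that contain its ports. This edge uses the ports and the sets $R(E)$ of the ears involved.

Every edge uses between one and ten vertices. Two edges conflict if a vertex used by one is close to a vertex used by the other.

**Step 3: Lemma 4 applies.** Take partitions, $q$ and $Y$ as in that lemma. Let $X_0$ be the set of vertices close to a vertex used by a member of $Y$. Then $|X_0|\le60q$. We need a crossing edge that uses no vertex of $X_0$.

Write $q=a+b+c$, where $a$, $b$ and $c$ are the contributions of the slot multigraphs, $\Gamma_{\rm ear}$ and $\Gamma_{\rm sw}$ respectively. One of them is at least $q/3$.

*Case $a\ge q/3$.* By (4) and assumption 1, the vertices carrying the $a$ relevant slots have at least $800q/12>60q$ neighbours in $W$. One of these lies outside $X_0$.

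*Case $b\ge q/3$.* At least $800q/3$ ears cross the partition of $\Gamma_{\rm ear}$. By (5), at most $120q$ ears $E$ have $R(E)\cap X_0\ne\emptyset$. So a suitable ear exists.

*Case $c\ge q/3$.* Let $\mathcal P$ be the partition of $\Gamma_{\rm sw}$. It has $c+1$ classes, and $|X_0|\le180c$. Suppose, for a contradiction, that every switch crossing $\mathcal P$ uses a vertex of $X_0$.

Put $m=\lceil c/2\rceil$. For $j=1,\dots,m$, we construct distinct classes $C_j$, distinct ears $E_j$, edges $x_jy_j$ of $E_j$, ports $w_j\in C_j$, and sets $X_j\supseteq X_{j-1}$ with
$$|X_j|\le180c+15j\le195c.$$

At stage $j$, merge $C_1,\dots,C_{j-1}$ into one class. At least $800(c-j+1)\ge400c$ ears cross the resulting partition. By (5), at most $390c$ ears $E$ have $R(E)\cap X_{j-1}\ne\emptyset$. So there is an ear $E_j$ with $R(E_j)\cap X_{j-1}=\emptyset$ that starts in a class $C_j\notin\{C_1,\dots,C_{j-1}\}$ of $\mathcal P$ and ends outside $C_j$. Put
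$$X'_j=X_{j-1}\cup\overline{R(E_j)}.$$

Let $y_j$ be the first vertex of $E_j$, after the initial one, that either is the final vertex or has no neighbour in $C_j\setminus X'_j$. Let $x_j$ be its predecessor. After deleting $x_jy_j$, we can redirect $x_j$ with a port $w_j\in C_j$. This port is either the initial vertex of $E_j$ or a new port outside $X'_j$.

Suppose $y_j$ is the final vertex, or has a neighbour in $W\setminus X'_j$. Then $y_j$ can be redirected with a port outside $C_j$ that is either old or outside $X_j'$. This gives a type 1 switch that crosses $\mathcal P$ and avoids $X_0$, contrary to our supposition. Therefore
$$y_j\in S\qquad\text{and}\qquad N_H(y_j)\cap W\subseteq X'_j.$$
Put $X_j=X'_j\cup\overline{\{w_j\}}$. We have added at most 15 vertices to $X_{j-1}$, and the stage is complete.

The distinct vertices $y_1,\dots,y_m$ together have at most $195c<800m$ neighbours in $W$. By assumption 1 they are not independent, so $y_iy_j$ is an edge for some $i<j$. Delete $x_iy_i$ and $x_jy_j$, add $y_iy_j$, and redirect $x_i$ and $x_j$ with ports $w_i$ and $w_j$.

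This is a valid type 2 switch. If $w_j$ is new, it avoids $X'_j\supseteq\overline{R(E_i)}\cup\overline{R(E_j)}$. If $w_i$ is new, it avoids $\overline{R(E_i)}$ by its choice. It also avoids $\overline{R(E_j)}$, because $R(E_j)$ avoids $X_i\supseteq\overline{\{w_i\}}$. The switch crosses $\mathcal P$ and uses no vertex of $X_0$, which is the desired contradiction.

Lemma 4 now selects an edge to $W$ for each slot, a spanning tree of ears, and a spanning tree of switches, with no conflicts. In particular, no ear is involved in two selected objects.

**Step 4: a connected even system.** Call an ear *active* if it is selected or is involved in a selected switch. Start with $F_1\cup F_2$ and the selected slot edges, and make three changes.

- For each slot on an active ear, replace its selected edge by its assigned end edge.
- Replace each join that meets an active ear by its two assigned end edges.
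- Add each active ear that is a single edge.

Call the result $J$. Every vertex of $S$ has degree 2 in $J$, and $J[S]\subseteq F_1\cup F_2$ has no cycle. Each edge of $J$ that meets $W$ is either a selected slot edge, or an ear edge whose ends in $W$ belong to $R(E)$ for an active ear $E$. By assumption 2 and the absence of conflicts, the vertices of $W$ have degree at most 1, and those of degree 1 form a spread set. Ignoring isolated vertices of $W$, we therefore have:

$(*)$ $J$ is a union of disjoint paths with ends in $W$ and interiors in $S$. It covers $S$, it contains $M$, and the ends of its paths form a spread set.

Every active ear is one of these paths.

Applying any set of selected switches preserves $(*)$. Indeed, different switches act on different ears. Each switch replaces its ears by paths with ends in $W$ that cover the same vertices of $S$. A new port is close to no other path end, by the definition of a switch and the absence of conflicts.

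Each switch changes the parity of the number of path ends in exactly the two strips containing its ports. The total number of path ends is even. By (P), we can apply some of the selected switches so that every strip contains an even number of path ends. The selected tree of ears is unaffected.

**Step 5: the Hamilton cycle.** In the resulting path system, identify each strip to a single vertex, keeping loops. This gives a connected multigraph with all degrees positive and even, so it has an Euler tour.

Fix a strip $Q$. Cutting the tour at its visits to $Q$ gives trails that pair up the path ends in $Q$. Let $\mu$ be this pairing. Take the cycle from Lemma 9 and substitute the trails for the edges of $\mu$. We obtain a closed trail that keeps all the previous edges and visits every vertex of $Q$ exactly once. Repeating this for each strip gives a Hamilton cycle of $H$ that contains $M$. ∎

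## 6. Proof of Theorem 2

Let $G$ satisfy the hypotheses, and let $s,t$ be distinct vertices. We find a Hamilton $s$–$t$ path. Put
$$L=4\cdot10^6,\qquad d=4Lr.$$

**Step 1: strips and an ordering.** Take a maximal family $\mathcal Q$ of disjoint strips of order $L$ in $G-\{s,t\}$. By Lemma 8 and the degree hypothesis, $|\mathcal Q|\ge2$. Let $W$ be the total vertex set of these strips, and let $U=V(G)\setminus W$.

By maximality and Lemma 8, every nonempty induced subgraph of $G[U\setminus\{s,t\}]$ has a vertex of degree less than $(3L+1)r$. Order $U$ by repeatedly removing such a vertex, and put $s,t$ last. Every vertex of $U$ then has at most $d$ later neighbours in $U$.

Let $S$ be the set of vertices of $U$ with at least $800r$ neighbours in $W$. Call the other vertices of $U$ *deep*. For a deep vertex $v$, let $N^-(v)$ be its set of earlier neighbours in $U\setminus\{s,t\}$. Then
$$|N^-(v)|\ge10^9r-800r-d-2>14d+6r.\tag{6}$$

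**Step 2: a private spider for each deep vertex.** A *spider* is the seven-vertex tree obtained by subdividing each edge of $K_{1,3}$ once. Deleting its centre leaves three disjoint edges, called its *legs*.

Any set of more than $6r$ neighbours of a vertex induces a graph of chromatic number at least 7. Such a graph has a subgraph of minimum degree at least 6, and so it contains a spider.

We claim that there are pairwise disjoint spiders, one inside $N^-(v)$ for each deep $v$. For each deep $v$, take a two-vertex multigraph whose edges are the spiders in $N^-(v)$. Two spiders conflict if they meet.

Consider $q\ge1$ deep vertices and at most $2q$ spiders. These spiders cover a set $X$ of at most $14q$ vertices. Each vertex of $X$ belongs to at most $d$ of the sets $N^-(v)$. So one of the $q$ deep vertices has $|N^-(v)\cap X|\le14d$. By (6), $N^-(v)\setminus X$ contains a spider. Lemma 4 proves the claim.

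**Step 3: ears.** Form $G^*$ from $G-\{s,t\}$ as follows. Contract each chosen spider to one vertex. For each $Q\in\mathcal Q$, add a new vertex adjacent to all vertices of $Q$. Let $T$ be the set of added vertices.

Let $X\subseteq V(G^*)\setminus T$. At most $|X|/L$ components of $G^*-X$ consist of a single vertex of $T$. The set $X$ corresponds to a set $\widetilde X$ of at most $7|X|$ vertices of $G$. The number of other components of $G^*-X$ is at most the number of components of $G-(\widetilde X\cup\{s,t\})$. By toughness, this is at most
$$\max\{1,(7|X|+2)/10^8\}\le1+|X|/L.$$
Thus $G^*-X$ has at most $1+2|X|/L$ components. Since $L/2\ge96\cdot20001$, Proposition 7 applies with $k=20000$.

Delete the ends in $T$ from the resulting paths. Lift them to disjoint paths of $G-\{s,t\}$, passing through each contracted spider along a path of that spider. Each spider is used by at most one path, and this path meets at most two of its legs. So for each deep $v$ we can fix a leg $a_vb_v$ of its spider with neither end on any of the paths.

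Cut the paths at their vertices in $W$, and keep the pieces whose ends lie in different strips. A path crossing a partition of $\mathcal Q$ has a piece crossing that partition. We therefore obtain a 20000-connecting family $\mathcal E_0$ of internally disjoint ears. Each vertex of $W$ is an end of at most two of them.

We next make the ends spread. Take 800 copies of the multigraph on $\mathcal Q$ defined by $\mathcal E_0$. Two edges conflict if an end of one ear is close to an end of the other. An ear conflicts with at most 12 ears. So, in the setting of Lemma 4, the set $Y$ excludes at most $24q$ edges of any one copy. Some copy has $|\mathcal P_i|-1\ge q/800$, and hence has at least $25q$ crossing edges.

Lemma 4 therefore applies. The union of the 800 trees is an 800-connecting family $\mathcal E\subseteq\mathcal E_0$ of vertex-disjoint ears whose ends form a spread set.

**Step 4: covering the deep vertices.** We construct a graph $F_0$ on $U$. Start with a single auxiliary edge $st$, whether or not $s$ and $t$ are adjacent in $G$. Process the deep vertices $v$ from last to first.

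- If $v$ lies on an ear of $\mathcal E$, add the edge $a_vb_v$.
- Otherwise add $va_v$. If $v$ had degree 0 before this step, add $vb_v$ as well.

The spiders are disjoint and avoid $s$ and $t$, and the spider of $v$ precedes $v$ in the ordering. So each vertex receives at most one edge outside its own step, and a deep vertex receives such an edge before its own step. It follows that:

- no edge of $F_0$ meets an ear of $\mathcal E$;
- every vertex of $S$ has degree at most 1 in $F_0$;
- every deep vertex not on an ear of $\mathcal E$ has degree 2 in $F_0$, and has an earlier neighbour in $F_0$.

The earliest vertex of a cycle would violate the last property, so $F_0$ has no cycle. Its nontrivial components are therefore paths with ends in $S$ and deep interior vertices.

**Step 5: applying the criterion.** Form a multigraph $H$ from $G[W\cup S]$ by adding two kinds of new edges.

- For each nontrivial component of $F_0$, add an edge between its ends. These edges form a matching $M$ on $S$.
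- For each subpath of an ear of $\mathcal E$ that has ends in $W\cup S$ and a nonempty interior consisting of deep vertices, add an edge between its ends.

The new edges represent paths with pairwise disjoint interiors, all consisting of deep vertices.

Using edges of the second kind, $\mathcal E$ becomes a family of ears of $H$ that satisfies assumption 2 of Proposition 10. Assumption 3 holds by Step 4. For assumption 1, let $I\subseteq S$ be independent in $H$, and hence in $G$. At least $800r|I|$ edges of $G$ join $I$ to $W$. Each vertex of $W$ meets at most $r$ of them, because $G$ is $K_{1,r+1}$-free. So $I$ has at least $800|I|$ neighbours in $W$.

Proposition 10 gives a Hamilton cycle of $H$ that contains $M$. Replace each of its new edges by the path it represents. We obtain a cycle of $G+st$ that contains every edge of $F_0$. The only vertices it can miss are deep vertices on ears of $\mathcal E$.

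For each missed vertex $v$, the edge $a_vb_v$ belongs to $F_0$ and so lies on the cycle. These edges are pairwise disjoint, and $v$ is adjacent to both $a_v$ and $b_v$. Replace each such edge by the path $a_vvb_v$. The result is a Hamilton cycle of $G+st$ through the auxiliary edge $st$. Deleting that edge leaves a Hamilton $s$–$t$ path of $G$. ∎
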